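\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\C}{{\mathbf C}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Transcendental dynamical degrees of pseudo-automorphisms]
{Transcendental dynamical degrees of pseudo-automorphisms of rational fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a primitive pseudo-automorphism $f$ of a smooth projective rational fourfold such that $\lambda_1(f)=\lambda_3(f)$ is a quadratic Salem number and $\lambda_2(f)$ is transcendental. Consequently, the $p$-th dynamical degree of a pseudo-automorphism of a compact K\"ahler manifold of dimension $d$ can be transcendental if and only if $2\leq p\leq d-2$. The map $f$ is explicit and defined over $\Q$. We express $\lambda_2(f)$ through the Green function of a random walk on $\Z^2\rtimes\Z/2$, and this function through periods of curves of genus $3$. We also show that $\lambda_2$ can take infinitely many values in a smooth family of pseudo-automorphisms.
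\end{abstract}
\maketitle

\section{Introduction}
\label{SectionIntroduction}

Let $X$ be a compact K\"ahler manifold of dimension $d$. A \emph{pseudo-automorphism} of $X$ is a bimeromorphic selfmap $f$ which is an isomorphism in codimension one. Such maps are a standard substitute for automorphisms in dimension at least $3$, and many examples are known on rational manifolds (see e.g.\ \cite{bedford-cantat-kim}, \cite{blanc}, \cite{perroni-zhang}). Pullback by $f$ on $H^2(X,\Z)$ is compatible with iteration. Hence the dynamical degrees $\lambda_1(f)$ and $\lambda_{d-1}(f)=\lambda_1(f^{-1})$ are algebraic integers, as they are for automorphisms. When $d\leq 3$ there are no other non-trivial dynamical degrees. When $d\geq 4$ one is led to the following.

\medskip
Question 1: Are all dynamical degrees of a pseudo-automorphism algebraic?
\medskip

Oguiso--Truong \cite[Theorem 1]{oguiso-truong} proved that if $d=4$ and $\lambda_1(f)$ is a Salem number, then $\lambda_2(f)=\lambda_1(f)^2$ or $\lambda_3(f)=\lambda_1(f)$. (As in their paper, we allow Salem numbers of degree $2$.) The second alternative leaves $\lambda_2(f)$ undetermined, so the simplest case of Question 1 is:

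\medskip
Question 2: If $d=4$ and $\lambda_1(f)=\lambda_3(f)$ is a Salem number, is $\lambda_2(f)$ algebraic?
\medskip

For general rational maps, dynamical degrees need not be algebraic. Bell--Diller--Jonsson \cite{bell-diller-jonsson} found a non-invertible selfmap of $\PP^2$ with transcendental $\lambda_1$, and Shao \cite{shao} derived from it a non-invertible polynomial selfmap of $\C^3$ with transcendental $\lambda_2$. Birational examples were given by Bell--Diller--Jonsson--Krieger \cite{bdjk} and by Sugimoto \cite{sugimoto}. In all these constructions the transcendental number comes from a first dynamical degree, through an infinite and aperiodic pattern of contracted divisors. A pseudo-automorphism contracts no divisor, so this mechanism is not available. See Kuznetsova \cite{kuznetsova} for a comparison of the relevant classes of birational maps.

Our main result answers both questions in the negative. Recall that $f$ is \emph{primitive} if it has no non-trivial invariant meromorphic fibration.

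\begin{theorem}
There are a smooth projective fourfold $X$, obtained from $\PP^4$ by successively blowing up $4$ points and $16$ smooth surfaces, and a pseudo-automorphism $f$ of $X$, both defined over $\Q$, such that:

1) $\lambda_1(f)=\lambda_3(f)=(25+4\sqrt{39})^4$, a Salem number.

2) $\lambda_2(f)$ is transcendental, and $\lambda_2(f)>\lambda_1(f)$.

3) $f$ is primitive.
\label{TheoremMain}\end{theorem}

The map is a commutator of rational shears of $\C^4$. Let $(a_1,a_2,a_3)=(0,2,3)$ and put
\begin{equation}\label{EquationData}
\begin{aligned}
q_0&=x_4, & v_0&=(1,1,1,0),\\
q_i&=(x_1-a_ix_4)(x_3+a_i^2x_4)-x_2^2,\quad & v_i&=(a_i,0,-a_i^2,1)\quad (i=1,2,3).
\end{aligned}
\end{equation}
Then
\begin{equation}\label{EquationMap}
g_i(x)=x+\frac{v_i}{q_i(x)^2-1},\qquad h=g_1g_2g_3g_2^{-1}g_1^{-1},\qquad f=g_0\,h\,g_0^{-1}h^{-1}.
\end{equation}

{\bf Remarks}.

1) It follows that $f$ is not $2$-algebraically stable on any K\"ahler model, and that the second degrees of its iterates satisfy no linear recurrence with constant coefficients.

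2) We will prove the formula $\lambda_2(f)^{1/4}+\lambda_2(f)^{-1/4}=50/\sqrt{y_0}$. Here $y_0$ is the root in $(0,1)$ of $2(1-y)G(y)=1$, and $G$ is the hyperelliptic integral \eqref{EquationIntegral}.

3) We do not know whether the topological entropy of $f$ attains the upper bound $\log\lambda_2(f)$ of \cite{dinh-sibony}, nor whether similar examples exist on Calabi--Yau manifolds.

\medskip
Our second result settles Question 1 for each dimension and each index.

\begin{theorem}
Let $0\leq p\leq d$. There is a pseudo-automorphism of a compact K\"ahler manifold of dimension $d$ with transcendental $\lambda_p$ if and only if $2\leq p\leq d-2$. For each $d\geq 4$, a single pseudo-automorphism of a smooth projective rational variety works for all these $p$.
\label{TheoremAllDimensions}\end{theorem}

The dynamical degrees of automorphisms are constant in smooth connected families. By varying $(a_1,a_2,a_3)$ we show that this also fails for pseudo-automorphisms.

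\begin{theorem}
The pair $(X,f)$ belongs to a smooth projective family of fourfolds with pseudo-automorphisms, over a Zariski open subset of $\C^3$, in which $\lambda_1$ and $\lambda_3$ are constant. This family contains a sequence of members whose second dynamical degrees are algebraic, are smaller than $\lambda_2(f)$, and converge to $\lambda_2(f)$.
\label{TheoremFamily}\end{theorem}

In Section \ref{SectionConstruction} we show that $f$ is a pseudo-automorphism because each $g_i$ fixes the exceptional divisors needed for the other three. This principle goes back to Blanc \cite{blanc}. We follow divisors as in Cantat--Cornulier \cite{cantat-cornulier}, and shears with poles act as reflections already in Noumi--Yamada \cite{noumi-yamada}. Section \ref{SectionCones} contains the main step. The image of a general plane under $f^n$ stays at bounded distance from a finite union of linear planes, and each $g_i$ acts on the multiplicities of these planes by an explicit linear involution. The planes are labelled by points of a conic, and the labels perform a random walk. In Section \ref{SectionWalk} this gives an implicit power series equation for $\lambda_2(f)$. Such an equation is also the starting point in \cite{bell-diller-jonsson}, where transcendence comes from Diophantine approximation. Our series is a period, and in Section \ref{SectionProofs} we apply W\"ustholz's analytic subgroup theorem \cite{wustholz}.

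\section{Construction of the pseudo-automorphism}
\label{SectionConstruction}

After recalling the facts on dynamical degrees that we need, we construct $X$ and compute $\lambda_1(f)$ and $\lambda_3(f)$.

\subsection{Dynamical degrees}
For a dominant meromorphic selfmap $f$ of a compact K\"ahler manifold $(X,\omega_X)$ of dimension $d$, the limits
$$\lambda_p(f)=\lim_{n\to\infty}\Big(\int_X(f^n)^*(\omega_X^p)\wedge\omega_X^{d-p}\Big)^{1/n}$$
exist and are bimeromorphic invariants (see \cite{dinh-sibony}, \cite{dinh-sibony-regularization}). If $f$ is bimeromorphic, then $\lambda_p(f)=\lambda_{d-p}(f^{-1})$. If $f$ is a birational selfmap of $\PP^d$, the integral is the degree of the strict transform under $f^n$ of a general linear subspace of dimension $p$.

Suppose that $\pi\circ f=g\circ\pi$, where $\pi:X\dashrightarrow Y$ is a dominant rational map of projective manifolds. The product formula of Dinh--Nguy\^en \cite{dinh-nguyen} says that
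\begin{equation}\label{EquationProduct}
\lambda_p(f)=\max_j\ \lambda_j(g)\,\lambda_{p-j}(f|\pi).
\end{equation}
Here $0\leq j\leq\dim Y$, $0\leq p-j\leq d-\dim Y$, and the $\lambda_l(f|\pi)\geq 1$ are the relative dynamical degrees.

\subsection{Notation}
Let $U\subset\C^3$ be the set of $a=(a_1,a_2,a_3)$ for which the three numbers
$$c_{ij}=c_{ji}=a_i+a_j\qquad(1\leq i<j\leq 3)$$
are distinct and non-zero. {\it In this section $a$ is any point of $U$, and $f$ is defined by \eqref{EquationData} and \eqref{EquationMap}.}

Write $V=\C^4$ and $\PP^4=V\cup D$. For $0\leq i\leq 3$, put $d_i=\deg q_i$ and $P_i=q_i^2-1$, and let $\pi_i:V\to V_i=V/\C v_i$ be the projection. The form $q_i$ descends to $V_i$, where it is non-degenerate if $i\geq1$. Choose a linear form $z_i$ on $V$ with $z_i(v_i)=1$. In the coordinates $(z,u)=(z_i,\pi_i)$ we have
$$g_i^{\eps}(z,u)=\big(z+\eps/P_i(u),\,u\big)\qquad(\eps=\pm1).$$
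Thus $g_i$ is an automorphism of the complement in $V$ of the two hypersurfaces $H_{i,\delta}=\{q_i=\delta\}$, $\delta=\pm1$.

For $j\neq i$, view $q_j$ as a polynomial in $z_i$ whose coefficients are functions on $V_i$, and let $\mu_{ij}$ be its degree. There are three cases.
\begin{itemize}
\item If $i,j\geq1$, then $\mu_{ij}=2$ and the leading coefficient is $-(a_i-a_j)^2c_{ij}\neq0$.
\item If $j=0$, then $\mu_{ij}=1$ and the leading coefficient is $1$.
\item If $i=0$, then $\mu_{ij}=1$ because $q_j(v_0)=0$. The leading coefficient is the linear form
\begin{equation}\label{EquationLeading}
L_j=x_1-2x_2+x_3+(a_j^2-a_j)x_4 .
\end{equation}
\end{itemize}

\subsection{The blowups}
Fix $i$ and a sign $\eps$. Blow up the point $[v_i]\in D$. The result is a $\PP^1$-bundle over the projective completion $\PP^3$ of $V_i$, and the exceptional divisor $E_i\simeq\PP^3$ is a section. Let $T_\delta\subset E_i$ be the closure of $\{q_i=\delta\}\subset V_i$. It is a plane or a smooth quadric.

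Locally on $\PP^3$ write $q_i-\delta=y_\delta/s^{d_i}$, where $s$ is an equation of the plane at infinity and $y_\delta$ is an equation of $T_\delta$. Then $e=1/(z_is)$ is a local equation of $E_i$. Consider the function
$$\zeta=z_iP_i=\frac{y_+y_-}{e\,s^{2d_i+1}}.$$

First blow up $T_+$. The exceptional divisor $E_{i,+}$ is a $\PP^1$-bundle over $T_+$ with fiber coordinate $y_+/e$, and it meets the strict transform of $E_i$ along $y_+/e=\infty$. On $T_+$ we have $y_-=2s^{d_i}$. So the closure of $\{\zeta=\eps\}$ in $E_{i,+}$ is the section $y_+/e=\eps s^{d_i+1}/2$, which is smooth and disjoint from the strict transform of $E_i$. Blow up this section, and call the exceptional divisor $F^\eps_{i,+}$.

The strict transform of $E_i$ is still $\PP^3$, and it has local equation $e'=e/y_+$. Now blow up the surface $T_-$ in it. The exceptional divisor $E_{i,-}$ has fiber coordinate $y_-/e'$, and the closure of $\{\zeta=\eps\}$ in $E_{i,-}$ is the section $y_-/e'=\eps s^{2d_i+1}$. Blow up this section, and call the exceptional divisor $F^\eps_{i,-}$.

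The four points $[v_i]$ are distinct. For $\underline\eps=(\eps_0,\ldots,\eps_3)\in\{\pm1\}^4$, let $X_{\underline\eps}$ be the smooth projective fourfold obtained by performing this construction at each $[v_i]$ with the sign $\eps_i$. Its prime divisors are those meeting $V$, together with $D$, $E_i$, $E_{i,\delta}$ and $F^{\eps_i}_{i,\delta}$. We identify prime divisors on different models when they define the same valuation.

At a general point of $E_i$, $E_{i,\delta}$ or $F^\eps_{i,\delta}$, the map $u=\pi_i$ is regular and $\xi=1/z_i$ is an equation of the divisor. The function fields of the three divisors are
$$\C(V_i),\qquad \C(T_\delta)(\zeta),\qquad \C(T_\delta)(w),\quad\mbox{where } w=z_i(\zeta-\eps).$$

\begin{lemma}
1) The map $g_i^\eps$ sends $F^{-\eps}_{i,\delta}$ to $H_{i,\delta}$ and $H_{i,\delta}$ to $F^{\eps}_{i,\delta}$. It preserves $D$, $E_i$ and $E_{i,\delta}$.

2) If $j\neq i$, then $g_j$ preserves each of $E_i$, $E_{i,\delta}$ and $F^{\pm}_{i,\delta}$.
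\label{LemmaDivisors}\end{lemma}

\begin{proof}
Write $z=z_i$.

1) The map $g_i^\eps$ is the identity at general points of $D$ and $E_i$, and it acts on $E_{i,\delta}$ by $\zeta\mapsto\zeta+\eps$. Moreover
$$(\xi,w)\circ g_i^\eps=\Big(\frac{P_i}{zP_i+\eps},\ z(zP_i+\eps)\Big),$$
which equals $(0,\eps z)$ on $H_{i,\delta}$. Hence $H_{i,\delta}$ is sent to $F^\eps_{i,\delta}$. The same statement for $-\eps$ gives the remaining assertion.

2) The leading coefficient of $q_j$ as a polynomial in $z$ does not vanish identically on $T_\delta$. (For $i=0$, a non-zero linear form cannot vanish on $\{x_4=\delta\}$.) So at a general point of each divisor in the statement, $z^2/P_j$ is regular, and its restriction to the divisor depends only on $u$. Therefore $g_j$ changes $z$ and $u$ by $O(\xi^2)$, and it changes $\zeta$ by $O(\xi)$. It thus induces the identity on $E_i$ and on $E_{i,\delta}$. On $F^\eps_{i,\delta}$ it fixes $u$, and it adds to $w=z^2P_i-\eps z$ the function $(z^2/P_j)\,dP_i(v_j)$, which depends only on $u$. This is a birational selfmap of $F^\eps_{i,\delta}$.
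\end{proof}

\begin{corollary}
Let $\underline\eps'$ be obtained from $\underline\eps$ by changing the $i$-th sign. Then $g_i^{-\eps_i}:X_{\underline\eps}\dashrightarrow X_{\underline\eps'}$ is an isomorphism in codimension one. In particular, $f$ is a pseudo-automorphism of $X=X_{(1,1,1,1)}$.
\label{CorollaryPseudo}\end{corollary}

\begin{proof}
The map $g_i$ permutes the prime divisors of $V$ other than $H_{i,\pm}$. By Lemma \ref{LemmaDivisors}, $g_i^{-\eps_i}$ therefore induces a bijection between the prime divisors of $X_{\underline\eps}$ and those of $X_{\underline\eps'}$. The twelve factors of $f$, in the order in which they are applied, are
\begin{equation}\label{EquationWord}
g_1^{-1},\ g_2^{-1},\ g_3^{-1},\ g_2,\ g_1,\ g_0^{-1},\qquad g_1^{-1},\ g_2^{-1},\ g_3,\ g_2,\ g_1,\ g_0 .
\end{equation}
For each $i$ the exponents of $g_i$ alternate, beginning with $-1$ and ending with $+1$.
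\end{proof}

The centers of the blowups vary smoothly with $a$. Hence the pairs $(X,f)$ form a smooth projective family over $U$.

\subsection{The first and third dynamical degrees}

\begin{proposition}
For every $a\in U$ we have $\lambda_1(f)=\lambda_3(f)=(25+4\sqrt{39})^4$.
\label{PropositionFirstDegree}\end{proposition}

\begin{proof}
Apply the factors of $f^n$ or $f^{-n}$ one at a time to a general line of $\PP^4$. The line avoids any given subset of codimension $2$, so its intersection numbers with prime divisors are transported by Corollary \ref{CorollaryPseudo}. At each stage the image is a curve in some $X_{\underline\eps}$ which meets $D$ once and is disjoint from all $E_i$ and $E_{i,\delta}$. Let $n_i$ be its intersection number with $F_i=F^{\eps_i}_{i,+}+F^{\eps_i}_{i,-}$. Its degree in $\PP^4$ is $1+\sum n_i$.

Up to multiples of the $E_i$ and $E_{i,\delta}$, the divisor of $P_j$ is
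$$H_{j,+}+H_{j,-}+F_j-2d_jD-2\sum_{i\neq j}\mu_{ij}F_i .$$
By Lemma \ref{LemmaDivisors}, a factor $g_j^{\pm1}$ thus fixes $n_i$ for $i\neq j$, and replaces $n_j$ by
$$2d_j-n_j+2\sum_{i\neq j}\mu_{ij}n_i .$$

Suppose that $(n_0,n_1,n_2,n_3)=(m,20b,4b,b)$, and put $l=4+2m$. The five factors of $h^{\pm1}$ successively give $n_1=l$, $n_2=5l$, $n_3=25l-b=:b'$, $n_2=4b'$ and $n_1=20b'$. So $h^{\pm1}$ and $g_0^{\pm1}$ act by the affine involutions
$$(b,m)\mapsto(100-b+50m,\ m),\qquad (b,m)\mapsto(b,\ 2-m+50b).$$
The linear part of their product, in either order, has determinant $1$ and trace $2498$. Its eigenvalues are the irrational numbers $(25\pm4\sqrt{39})^2$. The initial value $(0,0)$ differs from the fixed point by a non-zero rational vector, which cannot be an eigenvector. Since $f$ and $f^{-1}$ each act by the square of such a product, the result follows.
\end{proof}

\section{Cones at infinity}
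\label{SectionCones}

{\it In this section and the next one we assume that $c_{12},c_{13},c_{23}$ are distinct positive rational numbers, none of which is a square in $\Q$.} For $a=(0,2,3)$ they are $2,3,5$.

\subsection{A configuration of planes}
Let $\Gamma$ be the group generated by the three involutions $r_{ij}(\omega)=c_{ij}/\omega$ of $\C^*$. The orbit $\Gamma\cdot1$ is infinite. It lies in $\Q$, so it contains no fixed point of any $r_{ij}$. For $\omega\in\C^*$ put
$$n(\omega)=(1,\omega,\omega^2,0),\qquad W_i(\omega)=\C v_i+\C n(\omega).$$
Note that $n(1)=v_0$. For $(i,\omega)\neq(0,1)$, $W_i(\omega)$ is a plane contained in the cone $Q_i=\{q_i=0\}$, and we say that it is \emph{of type $i$}. These planes are pairwise distinct, and those of type $i$ cover a dense subset of $Q_i$.

Fix a very general linear plane $\Lambda\subset V$. It contains no $v_i$. It meets $Q_i$ in $d_i$ distinct lines, each of which lies in some $W_i(\omega)$. We may assume that the $\Gamma$-orbits of the seven labels $\omega$ so obtained contain neither $1$ nor any $\pm\sqrt{c_{ij}}$. Let $\Omega$ be the union of these orbits and $\Gamma\cdot1$, and put
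$$\W=\{\Lambda\}\cup\{W_i(\omega)\ :\ 0\leq i\leq3,\ \omega\in\Omega,\ (i,\omega)\neq(0,1)\}.$$

\begin{lemma}
Let $W\in\W$ be a plane which is not of type $j$. Then $W\cap Q_j$ consists of $d_j$ distinct lines $\ell$. If $j=0$ and $W=W_i(1)$, then $\ell=\C v_0$. In all other cases $v_j\notin W$, and the planes $\C v_j+\ell$ belong to $\W$. For $W=W_i(\omega)$ these planes are:

(i) $W_j(\omega)$ and $W_j(c_{ij}/\omega)$, if $i,j\geq1$;

(ii) $W_j(\omega)$ and $W_j(1)$, if $i=0$;

(iii) $W_0(\omega)$, if $j=0$ and $\omega\neq1$.
\label{LemmaPlanes}\end{lemma}

\begin{proof}
For $W=\Lambda$ this holds by construction. Let $x=\alpha\,n(\omega)+\beta v_i$ be a point of $W_i(\omega)$. If $j=0$, then $q_0(x)=\beta$. If $i=0$, then $q_j(x)=(\omega-1)^2\alpha\beta$ and $\omega\neq1$. If $i,j\geq1$, put $c=c_{ij}$ and $\beta'=(a_i-a_j)\beta$. Then
$$q_j(x)=\beta'\big((\omega^2-c)\alpha-c\beta'\big),$$
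and the two factors are not proportional because $\omega^2\neq c$. Where the second factor vanishes, we have $x=\beta v_j+(\alpha\omega^2/c)\,n(c/\omega)$. Finally, $v_j\in W$ would force $\C v_j$ to be one of the lines $\ell$, and this happens only in the stated case.
\end{proof}

Define a linear involution $\sigma_j$ of the free abelian group $\Z[\W]$ by
\begin{equation}\label{EquationSigma}
\sigma_j[W]=\begin{cases}-[W]&\mbox{if $W$ is of type $j$,}\\[2pt]
[W]+2\sum_\ell\,[\C v_j+\ell]&\mbox{otherwise,}\end{cases}
\end{equation}
where the sum is over the lines $\ell\neq\C v_j$ of $W\cap Q_j$.

\subsection{Tame surfaces}
Let $Z$ be an effective algebraic cycle of pure positive dimension in a vector space. Its \emph{cone at infinity} is the limit cycle $C(Z)=\lim_{t\to0}tZ$. It is the cone over the intersection cycle of the closure of $Z$ with the hyperplane at infinity, so $\deg C(Z)=\deg Z$. We use freely that proper intersections of cycles are continuous under such limits (see \cite[Chapters 10 and 11]{fulton}).

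Let $\Sigma\subset V$ be an irreducible surface satisfying the following condition.

\medskip
(A) $\Sigma$ lies at bounded distance from a finite union of planes of $\W$, and $\Lambda$ is a component of $C(\Sigma)$.
\medskip

Then $C(\Sigma)=\sum_{W\in\W}m_W(\Sigma)[W]$ with integers $m_W(\Sigma)\geq0$. Since $\Lambda$ occurs, $P_i$ does not vanish identically on $\Sigma$, and $\pi_i$ is generically finite on $\Sigma$. Let $N_i$ be the normalization of $\overline{\pi_i(\Sigma)}$ in the field $\C(\Sigma)$. It is a normal affine surface with a finite morphism $\pi_i:N_i\to V_i$, and $z_i$ is a rational function on it. We denote the polar divisor of this function by $(z_i)_\infty$.

The prime divisors of $N_i$ are exactly the divisorial valuations of $\C(\Sigma)$ along which $\pi_i$ is regular and non-constant. We call such a prime divisor \emph{relevant} if the cone at infinity of its image in $V_i$ contains a line $\pi_i(W)$, with $W\in\W$ of type $i$.

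\begin{definition}
The surface $\Sigma$ is \emph{$\underline\eps$-tame} if it satisfies (A) and, for each $i$:

(B$_i$) Along every relevant component of $(z_i)_\infty$, the function $z_i-\eps_i/P_i$ is regular.
\end{definition}

In particular $P_i$ vanishes along such a component. Any translate of $\Lambda$ is $\underline\eps$-tame for every $\underline\eps$, since in that case $(z_i)_\infty=0$.

The next lemma reads the multiplicities $m_W(\Sigma)$ on $N_i$.

\begin{lemma}
Assume that $\Sigma$ satisfies (A), and fix $i$.

1) $C(\pi_{i*}[N_i])=\sum_{W\not\ni v_i}m_W(\Sigma)\,[\pi_i(W)]$.

2) If $W\in\W$ is of type $i$, then $m_W(\Sigma)$ is the multiplicity of the line $\pi_i(W)$ in $C(\pi_{i*}(z_i)_\infty)$.
\label{LemmaMultiplicities}\end{lemma}

\begin{proof}
We drop the index $i$ from $\pi$, $z$, $v$ and $N$. Let $\mathcal F\subset\W$ be a finite set as in (A). In 2) we may assume that it contains $W$. Let $\mathcal L$ be the union of the lines $\pi(W')$ with $v\in W'\in\mathcal F$. On a plane not containing $v$, the function $z$ is linear in $u=\pi(x)$. So there is a constant $R$ such that, on $\Sigma$,
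\begin{equation}\label{EquationBound}
{\rm dist}(u,\mathcal L)>R\quad\Longrightarrow\quad|z|\leq R(1+|u|).
\end{equation}
Since $N$ is normal, $z$ is regular on the part of $N$ where ${\rm dist}(u,\mathcal L)>R$, and satisfies the same bound there.

1) Every component of $C(\pi_*[N])$ is a plane $\Pi=\pi(W')$ with $v\notin W'\in\mathcal F$. Let $\Delta\subset V_i$ be a small general closed linear disc, transverse to such a plane $\Pi$ at a general point. We may assume that $\Delta$ meets no $\pi(W'')\neq\Pi$ with $W''\in\mathcal F$. For small general $t$, the multiplicity of $\Pi$ is the number of points of $t\Sigma\cap\pi^{-1}(\Delta)$. By \eqref{EquationBound} these points stay in a compact set as $t\to0$. Hence their number is $C(\Sigma)\cdot\pi^{-1}(\Delta)=\sum_{\pi(W')=\Pi}m_{W'}(\Sigma)$.

2) Choose $u_0\in\pi(W)$ and a linear form $l$ on $V_i$ with $l(u_0)=1$. Let $\mathcal B$ be a small closed ball around $u_0$ in the plane $\{l=1\}$, with $\mathcal B\cap\mathcal L=\{u_0\}$. For small general $t$, consider the compact set
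$$N(t)=\{x\in N\ :\ t\pi(x)\in\mathcal B\}.$$
It lies in the smooth curve $\{l\circ\pi=1/t\}$, on which $z$ is meromorphic. By \eqref{EquationBound}, we have $|tz|\leq R'$ over $\partial\mathcal B$, with $R'$ independent of $t$. Hence $tz$ takes all values in $\{|z_0|>R'\}\cup\{\infty\}$ equally often on $N(t)$.

By \eqref{EquationBound} again, $C(\pi_*(z)_\infty)$ is supported in $\mathcal L$. So the number of poles of $z$ on $N(t)$ is the multiplicity of $\pi(W)$ in this cone. On the other hand, fix a general $z_0$ of large modulus. The set $\{z_0\}\times\mathcal B\subset V$ meets the planes of $\mathcal F$ only at the point $(z_0,u_0)$. This point lies on $W$ alone, and the intersection there is transverse. So for small general $t$ the set $\{z_0\}\times\mathcal B$ meets $t\Sigma$ in $m_W(\Sigma)$ points. Since $(t,z_0)$ is general, these points correspond bijectively to the solutions of $tz=z_0$ on $N(t)$.
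\end{proof}

\subsection{The reflection formula}

\begin{proposition}
Let $\Sigma$ be $\underline\eps$-tame, and let $\Sigma'$ be its strict transform under $g_i^{-\eps_i}$. Then $\Sigma'$ is $\underline\eps'$-tame, where $\underline\eps'$ is obtained by changing the $i$-th sign, and
$$C(\Sigma')=\sigma_i\,C(\Sigma).$$
\label{PropositionReflection}\end{proposition}

\begin{proof}
Write $g=g_i^{-\eps_i}$. We identify $\C(\Sigma')$ with $\C(\Sigma)$ by means of $g$.

{\it Step 1: Condition (A).} Let $x\in\Sigma$ with $P_i(x)\neq0$. Write $x=x'+x''$, where $x''$ is bounded and $x'$ lies in one of the finitely many planes $W$ of (A). If $|P_i(x)|\geq1$ or $v_i\in W$, then $g(x)$ is at bounded distance from $W$.

Otherwise $q_i(x)$ is bounded, and so $q_i(x')=O(1+|x'|^{d_i-1})$. By Lemma \ref{LemmaPlanes}, $q_i|_W$ is a product of $d_i$ independent linear forms. If $d_i=2$, the larger of the two is comparable to $|x'|$. So in both cases one of the forms is bounded at $x'$, and $x$ is at bounded distance from a line $\ell\subset W\cap Q_i$. Since $g(x)\in x+\C v_i$, the point $g(x)$ is at bounded distance from the plane $\C v_i+\ell\in\W$. All bounds are uniform in $x$, and the points $g(x)$ are dense in $\Sigma'$. This proves the first half of (A) for $\Sigma'$.

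As $t\to0$, the maps $x\mapsto t\,g^{\pm1}(x/t)$ converge to the identity, locally uniformly on $V\setminus Q_i$. Hence
\begin{equation}\label{EquationOtherTypes}
m_W(\Sigma')=m_W(\Sigma)\quad\mbox{if $W$ is not of type $i$.}
\end{equation}
Taking $W=\Lambda$ completes the proof of (A).

{\it Step 2: Condition (B$_i$).} Since $\pi_i\circ g=\pi_i$, the surface $N_i$ is the same for $\Sigma$ and $\Sigma'$. The function $z=z_i$ is replaced by $z'=z-\eps_i/P_i$. Consider a relevant prime divisor of $N_i$. If $z$ has a pole along it, then by (B$_i$) the function $z'$ is regular, and the order of the pole is the order of vanishing of $P_i$. If $z$ is regular along it, then $z'$ has the same polar part as $-\eps_i/P_i$. This proves (B$_i$) for $\Sigma'$, with the sign $-\eps_i$. It also shows that
\begin{equation}\label{EquationPoles}
(z)_\infty+(z')_\infty={\rm div}(P_i)\quad\mbox{along every relevant prime divisor of $N_i$.}
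\end{equation}

{\it Step 3: Condition (B$_j$) for $j\neq i$.} Let $(z,u)$ and $(z',u')$ be the coordinates $(z_j,\pi_j)$ on $\Sigma$ and on $\Sigma'$. Let $\nu$ be the valuation of a relevant component of $(z')_\infty$, and put $e=-\nu(z')>0$.

The leading coefficient of $q_i$, as a polynomial in $z'$, is a unit for $\nu$. This is clear if $j\geq1$. If $j=0$, the coefficient is the linear form $L_i$ of \eqref{EquationLeading}, and
$$L_i(n(\omega))=(\omega-1)^2 .$$
So $L_i$ does not vanish on any plane of type $0$, and hence it does not vanish identically on a relevant curve.

It follows that $\nu(1/P_i)\geq2e$. So $z-z'$ and the components of $u-u'$ have valuation at least $2e$. In particular, $\nu$ is also a relevant component of $(z)_\infty$ for $\Sigma$, with the same image in $V_j$. By (B$_j$) for $\Sigma$, the function $z-\eps_j/P_j(u)$ is regular, and $\nu(P_j(u))=e$. Since $\nu(P_j(u')-P_j(u))\geq2e$, the difference $1/P_j(u')-1/P_j(u)$ is regular. Therefore $z'-\eps_j/P_j(u')$ is regular.

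{\it Step 4: The planes of type $i$.} By the projection formula, the cycle $t\,\pi_{i*}{\rm div}(P_i)$ is the intersection of $t\,\pi_{i*}[N_i]$ with $\{q_i^2=t^{2d_i}\}$. By Lemma \ref{LemmaPlanes} and Lemma \ref{LemmaMultiplicities} 1), this intersection remains proper at $t=0$, and
$$C\big(\pi_{i*}{\rm div}(P_i)\big)=2\sum_{W'\not\ni v_i}m_{W'}(\Sigma)\sum_{\ell\subset W'\cap Q_i}[\pi_i(\ell)].$$
Let $W$ be of type $i$. By definition, only relevant prime divisors contribute to the multiplicity of $\pi_i(W)$ in a cone at infinity. So \eqref{EquationPoles} and Lemma \ref{LemmaMultiplicities} 2), applied to $\Sigma$ and to $\Sigma'$, give
$$m_W(\Sigma)+m_W(\Sigma')=2\sum_{W'\not\ni v_i}m_{W'}(\Sigma)\ \#\{\ell\subset W'\cap Q_i\ :\ \C v_i+\ell=W\}.$$
Together with \eqref{EquationOtherTypes}, this says that $C(\Sigma')=\sigma_iC(\Sigma)$.
\end{proof}

We write $|\cdot|$ for the sum of the coefficients of a formal linear combination.

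\begin{corollary}
Put $\rho=\sigma_1\sigma_2\sigma_3\sigma_2\sigma_1$. The cycles $(\sigma_0\rho)^n[\Lambda]$, $n\geq0$, are effective, and
$$\lambda_2(f)=\lim_{n\to\infty}\big|(\sigma_0\rho)^{2n}[\Lambda]\big|^{1/n}.$$
\label{CorollaryDegrees}\end{corollary}

\begin{proof}
Start with a very general translate of $\Lambda$, and apply Proposition \ref{PropositionReflection} to the factors \eqref{EquationWord} repeatedly.
\end{proof}

\section{The second dynamical degree and a random walk}
\label{SectionWalk}

\subsection{The random walk}
In the group ring $\Z[\Gamma]$ put $A_{ij}=2(1+r_{ij})$ and
\begin{equation}\label{EquationPhi}
\varphi=1+A_{13}+A_{23}+A_{12}A_{23}=9+4r_{12}r_{23}+6r_{23}+4r_{12}+2r_{13}.
\end{equation}
Then $|\varphi|=25$. Let $\varphi^*$ be obtained from $\varphi$ by inverting the group elements. The element $M=\varphi\varphi^*/625$ is a symmetric probability measure whose support generates $\Gamma$. It defines a random walk on $\Omega$. Let $p_n$ be the probability that the walk started at $1\in\Omega$ is at $1$ after $n$ steps, and let
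$$G(y)=\sum_{n\geq0}p_ny^n\qquad(0\leq y<1)$$
be the Green function.

\begin{lemma}
The function $(1-y)G(y)$ decreases strictly from $1$ to $0$ on $[0,1)$. In particular, there is a unique $y_0\in(0,1)$ with $2(1-y_0)G(y_0)=1$.
\label{LemmaRoot}\end{lemma}

\begin{proof}
The operator $M$ on $\ell^2(\Gamma\cdot1)$ is self-adjoint, with spectrum in $[0,1]$. A fixed vector would be $\Gamma$-invariant, and hence zero because the orbit is infinite. By the spectral theorem, $(1-y)G(y)$ is an average of the functions $(1-y)/(1-y\tau)$ over $\tau\in[0,1)$. Each of these decreases strictly from $1$ to $0$.
\end{proof}

Let $\Omega'=\Omega\setminus\{1\}$, and let ${\rm pr}:\Z[\Omega]\to\Z[\Omega']$ delete the coefficient of $[1]$. For $m\in\Z[\Omega']$ put $Jm=m+|m|\,[1]$. The operators $J$ and ${\rm pr}$ encode cases (ii) and (iii) of Lemma \ref{LemmaPlanes}. Extending scalars, we define the operator $K={\rm pr}\circ M\circ J$, which has non-negative entries.

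\begin{lemma}
Let $m\in\Z[\Omega']$ be non-zero with non-negative coefficients. Then the series $S_m(y)=\sum_{n\geq0}|K^nm|\,y^n$ has radius of convergence $y_0$, and it tends to $+\infty$ as $y$ increases to $y_0$.
\label{LemmaRenewal}\end{lemma}

\begin{proof}
Put $\Phi=\sum_ny^nJK^nm$. The coefficient of $[1]$ in $\Phi$ is $S_m$, and $|\Phi|=2S_m$. Away from $[1]$, the series $\Phi$ agrees with $m+yM\Phi$. Hence
$$\Phi=(1-yM)^{-1}(m+\tau[1])$$
for some scalar power series $\tau$. Let $G_m$ be the coefficient of $[1]$ in $(1-yM)^{-1}m$. Taking the coefficient of $[1]$, and then the sum of all coefficients, we obtain
$$S_m=G_m+\tau G,\qquad 2(1-y)S_m=|m|+\tau .$$
Eliminating $\tau$ gives
$$S_m=\frac{|m|\,G-G_m}{2(1-y)G-1}.$$
A walk started in $\Omega'$ needs at least one step to reach $1$. Decomposing at the first visit gives $G_m\leq y\,|m|\,G$ on $[0,1)$, so the numerator is positive there. By Lemma \ref{LemmaRoot}, $S_m$ continues analytically along $[0,y_0)$ and tends to $+\infty$ at $y_0$. Its coefficients are non-negative, so its radius of convergence is $y_0$ by Pringsheim's theorem.
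\end{proof}

\subsection{A formula for the second dynamical degree}

\begin{proposition}
We have $\lambda_2(f)^{1/4}+\lambda_2(f)^{-1/4}=50/\sqrt{y_0}$.
\label{PropositionSecondDegree}\end{proposition}

\begin{proof}
Extend $\omega\mapsto[W_i(\omega)]$ to a linear map $W_i$ with values in $\Z[\W]$. It is defined on $\Z[\Omega]$ if $i\geq1$, and on $\Z[\Omega']$ if $i=0$. By \eqref{EquationSigma} we can write $\sigma_j=1+W_j\psi_j$ with linear maps $\psi_j$, and $\psi_jW_j=-2$. For distinct $i,j\geq1$, Lemma \ref{LemmaPlanes} gives
$$\psi_jW_i=A_{ij},\qquad\psi_jW_0=2J,\qquad\psi_0W_i=2\,{\rm pr}.$$
Therefore $\rho=1+B\psi$, where $\psi=\psi_3\sigma_2\sigma_1$ and
$$B=\sigma_1\sigma_2W_3=W_3+W_2A_{23}+W_1(A_{13}+A_{12}A_{23}).$$
The same rules give
$$\psi B=-2,\qquad\psi_0B=2\,{\rm pr}\,\varphi,\qquad\psi W_0=2(1+A_{13}+A_{23}+A_{23}A_{12})J=2\varphi^*J.$$

Put $\alpha=\psi[\Lambda]$ and $\beta=\psi_0[\Lambda]$. Both are non-zero with non-negative coefficients. By induction,
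$$(\sigma_0\rho)^n[\Lambda]=[\Lambda]+Bb_n+W_0m_n,$$
where $b_0=m_0=0$ and
\begin{equation}\label{EquationRecursion}
b_{n+1}+b_n=\alpha+2\varphi^*Jm_n,\qquad m_{n+1}+m_n=\beta+2\,{\rm pr}\,\varphi\,b_{n+1}.
\end{equation}
The coefficients of $b_n$ and $m_n$ are multiplicities of planes of type $3$ and of type $0$. They are non-negative by Corollary \ref{CorollaryDegrees}. Eliminating $b_n$, we obtain for $n\geq1$
$$m_{n+1}+2m_n+m_{n-1}=\gamma+2500\,Km_n,\qquad\mbox{where }\gamma=2\beta+2\,{\rm pr}\,\varphi\,\alpha.$$
In terms of generating series, this reads
$$\big((1+x)^2-2500\,xK\big)\sum_nm_nx^n=x\,m_1+\frac{x^2}{1-x}\,\gamma .$$
Hence, with $y=2500x/(1+x)^2$,
$$\sum_n|m_n|\,x^n=\frac{1}{(1+x)^2}\Big(x\,S_{m_1}(y)+\frac{x^2}{1-x}\,S_\gamma(y)\Big).$$
The function $y(x)$ is increasing on $[0,1]$. Let $x_0\in(0,1)$ be the solution of $y(x_0)=y_0$. By Lemma \ref{LemmaRenewal} and Pringsheim's theorem, the series on the left has radius of convergence $x_0$.

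The total degree is $\big|(\sigma_0\rho)^n[\Lambda]\big|=1+25|b_n|+|m_n|$, and \eqref{EquationRecursion} gives $|b_{n+1}|\leq|\alpha|+100|m_n|$. So the upper limit of the $n$-th roots of the total degrees is $1/x_0$. By \eqref{EquationRecursion}, each total degree is at most a constant times the previous one, so this upper limit is attained along even $n$. Corollary \ref{CorollaryDegrees} now gives $\lambda_2(f)=x_0^{-2}$. Finally, $x_0^{1/2}+x_0^{-1/2}=50/\sqrt{y_0}$.
\end{proof}

\section{Proofs of the main results}
\label{SectionProofs}

\subsection{The Green function as a period}
{\it In this subsection $a=(0,2,3)$, so that $(c_{12},c_{13},c_{23})=(2,3,5)$.}

\begin{lemma}
Let $0<y<1$ and $k=25/\sqrt y$. Put
$$\Delta_\pm(s)=3(k\pm2-s)^2-2s^2+38,\qquad R(s)=(s^2-25)(169-s^2)\Delta_+(s)\Delta_-(s).$$
Then $R$ has eight distinct real roots, and
\begin{equation}\label{EquationIntegral}
G(y)=\frac{3k}{\pi}\left(\int_5^{13}\frac{s(k-s)\,ds}{\sqrt{R(s)}}-\int_{-13}^{-5}\frac{s(k-s)\,ds}{\sqrt{R(s)}}\right).
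\end{equation}
\label{LemmaIntegral}\end{lemma}

\begin{proof}
Put $k'=k\pm2>23$. The roots of $\Delta_\pm$ are $3k'-\sqrt{6k'^2-38}$ and $3k'+\sqrt{6k'^2-38}$. They are real and distinct. Both exceed $13$, because $3k'>13$ and $\Delta_\pm(13)=3(k'-13)^2-300>0$. A common root of $\Delta_+$ and $\Delta_-$ would have to be $s=k$, but $\Delta_\pm(k)=50-2k^2\neq0$. This proves the first assertion.

The elements $t_1=r_{12}r_{23}$ and $t_2=r_{13}r_{23}$ of $\Gamma$ are the multiplications by $2/5$ and $3/5$. They generate a subgroup $\Z^2$ of index $2$, on which $r_{23}$ acts by inversion. No element of the other coset fixes $1$, because $5\,(2/5)^l(3/5)^{l'}\neq1$ for all integers $l,l'$. So $1$ has trivial stabilizer, and $p_n$ is the coefficient of the identity in $M^n$.

This coefficient is the average, over $|w_1|=|w_2|=1$, of half the trace in the unitary representation
$$t_l\mapsto\begin{pmatrix}w_l&0\\0&\overline{w}_l\end{pmatrix},\qquad r_{23}\mapsto\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
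By \eqref{EquationPhi}, $\varphi=(9+4t_1)+(6+4t_1+2t_2)r_{23}$. Put $s=|9+4w_1|$ and $r=|6+4w_1+2w_2|$. The matrix of $\varphi\varphi^*$ has trace $2(s^2+r^2)$ and determinant $(s^2-r^2)^2$, so its eigenvalues are $(s\pm r)^2$. Note that $s+r\leq25<k$. Thus $G(y)$ is the average of
$$\frac12\sum_\pm\frac{k^2}{k^2-(s\pm r)^2}=\frac k2\sum_\pm\frac{k\pm s}{(k\pm s)^2-r^2}.$$

Fix $w_1$ and put $b=|6+4w_1|$, so that $b^2=(2s^2-38)/3$. Then $r^2=b^2+4+4b\cos\theta$, with $\theta$ uniformly distributed. The average over $\theta$ of $1/((k-s)^2-r^2)$ is
$$\Big(\big((k-s-2)^2-b^2\big)\big((k-s+2)^2-b^2\big)\Big)^{-1/2}=\frac{3}{\sqrt{\Delta_+(s)\Delta_-(s)}},$$
and the same holds with $-s$ in place of $s$. Finally $s^2=97+72\,{\rm Re}\,w_1$, so $s$ has density
$$\frac{2s}{\pi\sqrt{(s^2-25)(169-s^2)}}$$
on $[5,13]$. This gives \eqref{EquationIntegral}.
\end{proof}

We use the analytic subgroup theorem of W\"ustholz \cite{wustholz} in the following form. Let $\mathcal G$ be a connected commutative algebraic group over $\overline\Q$, and let $u\in{\rm Lie}\,\mathcal G_\C$ satisfy $\exp(u)\in\mathcal G(\overline\Q)$. Then the smallest subspace defined over $\overline\Q$ which contains $u$ is the Lie algebra of a connected algebraic subgroup of $\mathcal G$. The next lemma is a well-known consequence.

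\begin{lemma}
Let $\vartheta$ be a holomorphic $1$-form on a smooth projective curve, both defined over $\overline\Q$, and let $\gamma$ be an integral $1$-cycle. Then $\pi^{-1}\int_\gamma\vartheta$ is zero or transcendental.
\label{LemmaWustholz}\end{lemma}

\begin{proof}
Suppose that $\int_\gamma\vartheta=2\pi\sqrt{-1}\,\beta$ with $\beta\in\overline\Q$. Take $\mathcal G={\rm Jac}\times{\mathbf G}_m$ and $u=(\gamma,2\pi\sqrt{-1})$. We obtain a connected subgroup $\mathcal H$ whose Lie algebra contains $u$ and is annihilated by $\vartheta-\beta\,dt/t$. Since the second component of $u$ is non-zero, $\mathcal H$ maps onto ${\mathbf G}_m$. So $\mathcal H$ is not complete, and its projection to ${\rm Jac}$ has infinite kernel. Hence $\mathcal H\supset0\times{\mathbf G}_m$, which forces $\beta=0$.
\end{proof}

\begin{corollary}
$G(y)$ is transcendental for every algebraic $y\in(0,1)$.
\label{CorollaryTranscendental}\end{corollary}

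\begin{proof}
By Lemma \ref{LemmaIntegral}, the equation $\eta^2=R(s)$ defines a hyperelliptic curve of genus $3$ over $\overline\Q$. The form $\vartheta=s(k-s)\,ds/\eta$ is holomorphic, because its numerator has degree $2$. Both integrals in \eqref{EquationIntegral} run between branch points. Hence $2\pi G(y)/(3k)$ is a period of $\vartheta$. It is non-zero since $G(y)\geq1$, so Lemma \ref{LemmaWustholz} applies.
\end{proof}

\subsection{A criterion for primitivity}

\begin{lemma}
Let $f$ be a birational selfmap of a smooth projective fourfold $X$. If $\lambda_1(f)$ and $\lambda_3(f)$ are algebraic and $\lambda_2(f)$ is transcendental, then $f$ is primitive.
\label{LemmaPrimitive}\end{lemma}

\begin{proof}
Suppose that $\pi\circ f=g\circ\pi$, where $\pi:X\dashrightarrow Y$ is dominant and $0<\dim Y<4$. Then $Y$ is Moishezon. After Stein factorization and a change of models, we may assume that $Y$ is smooth and projective and that $\pi$ is a morphism with connected fibers. Since $\lambda_4(f)=1$, formula \eqref{EquationProduct} shows that $g$ is birational and that the top relative degree is $1$.

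If $\dim Y=1$ or $3$, then \eqref{EquationProduct} gives $\lambda_2(f)=\max\{\lambda_1(f),\lambda_3(f)\}$, a contradiction.

If $\dim Y=2$, then $\lambda_2(f)=\lambda_1(g)\lambda_1(f|\pi)$. The first factor is algebraic by Diller--Favre \cite{diller-favre}. For the second, let $S$ be the geometric generic fiber. The map $f$ induces a birational selfmap $\phi$ of the scheme $S$, covering an automorphism of the ground field, and $\lambda_1(f|\pi)$ is the growth rate of $(\phi^n)^*$ on ${\rm NS}(S)$ (see \cite[Theorem B]{abboud-xie}). The stabilization theorem of \cite{diller-favre} holds for such maps as well. We recall the argument, in the form given by Birkett \cite{birkett}.

Suppose that there is an orbit $x_0,\ldots,x_l$ with $x_0\in{\rm Ind}(\phi^{-1})$ and $x_l\in{\rm Ind}(\phi)$, and take one with $l$ minimal. Its points are distinct, and $\phi$ is a local isomorphism at $x_0,\ldots,x_{l-1}$. Blow up $S$ at all $l+1$ points. If $Z$ is the minimal resolution of $\phi$, then the blowup of $Z$ at the $l$ points over $x_0,\ldots,x_{l-1}$ resolves the new map. So the number of blowups needed to resolve $\phi$ drops. After finitely many steps no such orbit exists, and then $(\phi^n)^*=(\phi^*)^n$ on ${\rm NS}(S)$. Thus $\lambda_1(f|\pi)$ is algebraic, and so is $\lambda_2(f)$, a contradiction.
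\end{proof}

\subsection{Proof of Theorem \ref{TheoremMain}}
Take $a=(0,2,3)$. By Corollary \ref{CorollaryPseudo}, $f$ is a pseudo-automorphism of $X$, and both are defined over $\Q$. Part 1) is Proposition \ref{PropositionFirstDegree}; the number in question is the larger root of $t^2-6240002\,t+1$.

If $y_0$ were algebraic, then $G(y_0)=1/(2-2y_0)$ would be algebraic, contrary to Corollary \ref{CorollaryTranscendental}. So $y_0$ is transcendental, and by Proposition \ref{PropositionSecondDegree} so is $\lambda_2(f)$. Since $\lambda_1(f)^{1/4}+\lambda_1(f)^{-1/4}=50$ and $y_0<1$, we have $\lambda_2(f)>\lambda_1(f)$. This proves 2). Part 3) follows from Lemma \ref{LemmaPrimitive}. \qed

\subsection{Proof of Theorem \ref{TheoremAllDimensions}}
For any pseudo-automorphism in dimension $d$ we have $\lambda_0=\lambda_d=1$. Moreover, $\lambda_1$ and $\lambda_{d-1}$ are eigenvalues of the map and of its inverse on $H^{1,1}\subset H^2(X,\C)$ (see \cite[Section 2]{oguiso-truong}). Both maps preserve $H^2(X,\Z)$, so these numbers are algebraic.

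Conversely, let $d\geq4$ and let $(X,f)$ be as in Theorem \ref{TheoremMain}. Then $f\times{\rm id}$ is a pseudo-automorphism of $X\times\PP^{d-4}$. By \eqref{EquationProduct}, its $p$-th dynamical degree is the maximum of the $\lambda_j(f)$ with $0\leq j\leq 4$ and $p-d+4\leq j\leq p$. For $2\leq p\leq d-2$ this maximum is $\lambda_2(f)$. \qed

\subsection{Proof of Theorem \ref{TheoremFamily}}
We use the family over $U$ from Section \ref{SectionConstruction}. By Proposition \ref{PropositionFirstDegree}, $\lambda_1$ and $\lambda_3$ are constant in it. For $N\geq2$ consider the member with
$$(c_{12},c_{13},c_{23})=(2,\ 6,\ 2\cdot3^N).$$
It satisfies the assumption of Section \ref{SectionCones}. Denote its group, Green function and root by $\Gamma_N$, $G_N$ and $y_N$. We keep $\Gamma$, $G$ and $y_0$ for the member of Theorem \ref{TheoremMain}.

The group $\Gamma_N$ is infinite dihedral, and the stabilizer of $1$ in it is trivial. It is a quotient of $\Gamma$, in which $t_1$ and $t_2$ become the multiplications by $3^{-N}$ and $3^{1-N}$. The kernel is non-trivial, but any given non-trivial element of $\Gamma$ lies outside it for large $N$. Hence the return probabilities satisfy $p_n^{(N)}\geq p_n$, with strict inequality for some $n$, and with equality when $n$ is fixed and $N$ is large. So $G_N>G$ and $G_N\to G$ on $(0,1)$. Lemma \ref{LemmaRoot} gives $y_N>y_0$ and $y_N\to y_0$. By Proposition \ref{PropositionSecondDegree}, the second dynamical degrees of these members are smaller than $\lambda_2(f)$ and converge to it.

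Finally, as in the proof of Lemma \ref{LemmaIntegral}, $G_N(y)$ is the average over the circle $|w|=1$ of a function in $\Q(y,w)$. By the residue theorem, $G_N$ is algebraic over $\Q(y)$. Hence $y_N$ is a zero of the non-zero algebraic function $2(1-y)G_N(y)-1$, and so it is an algebraic number. By Proposition \ref{PropositionSecondDegree}, the corresponding second dynamical degree is algebraic too. \qed

\end{document}
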